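\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\HH}{\mathbb H}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}\newcommand{\M}{\mathsf M}\newcommand{\PP}{\mathcal P}
\newcommand{\hh}{\mathsf h}\newcommand{\vv}{\mathsf v}\newcommand{\Sone}{\mathsf S_1}
\newcommand{\bA}{\mathbf A}\newcommand{\bB}{\mathbf B}\newcommand{\bN}{\mathbf N}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title{Vertical versus horizontal inequalities at the endpoint: uniformly convex spaces and the trace class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the vertical versus horizontal isoperimetric inequality of Naor and Young to functions with values in any Banach space whose modulus of uniform convexity has power type $q$. The exponent is $q$ on Heisenberg groups of dimension at least $5$ and $\max\{q,4\}$ in dimension $3$, and both are optimal. We also prove the inequality for the trace class $\Sone$, up to lower order factors. Consequently the $\Sone$ distortion of a word ball of radius $n$ is $(\log n)^{1/2-o(1)}$ in dimension at least $5$ and $(\log n)^{1/4-o(1)}$ in dimension $3$. In the opposite direction, the $3$-dimensional discrete Heisenberg group embeds bi-Lipschitzly into $L_1/H^1$, a space of cotype $2$.
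\end{abstract}
\maketitle

\section{Introduction}

We state the results on the discrete Heisenberg groups, where their geometric consequences are found, and prove them on the continuous groups. The group $\HH_\Z^{2k+1}$ has generators $a_1,b_1,\dots,a_k,b_k,c$, where $[a_i,b_i]=c$ and all other pairs of generators commute. Put $\mathfrak S_k=\{a_i^{\pm1},b_i^{\pm1}\}_{i=1}^k$. For a Banach space $X$, a finitely supported $f:\HH_\Z^{2k+1}\to X$ and an integer $t\ge1$, write
\[
\hh(f)=\sum_{x}\sum_{s\in\mathfrak S_k}\|f(xs)-f(x)\|,\qquad \vv_t(f)=\sum_x\|f(xc^t)-f(x)\|.
\]
We are interested in the inequality
\begin{equation}\label{main}
\bigg(\sum_{t=1}^\infty\frac{\vv_t(f)^r}{t^{1+r/2}}\bigg)^{1/r}\lesssim_X\frac{\hh(f)}k .
\end{equation}
Set $q_1=4$ and $q_k=2$ for $k\ge2$. When $X=\R$, Naor and Young proved \eqref{main} with $r=q_k$, in \cite{NY18} for $k\ge 2$ and in \cite{NY22} for $k=1$. The main theorem of \cite{NY18}, $|\partial_\vv\Omega|\lesssim\frac1k|\partial_\hh\Omega|$, is the case $k\ge2$, $f=\mathbf 1_\Omega$. Their proofs pass to level sets, so they apply to real-valued functions and, by integration, to $L_1$-valued ones.

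Recall that $X$ has modulus of uniform convexity of power type $q\ge 2$ if for some $c_X>0$ all unit vectors satisfy $\|x+y\|\le2-c_X\|x-y\|^q$. For such $X$, Lafforgue and Naor \cite{LaN14} proved the analogue of \eqref{main} in which the sums over $x$ are $\ell_p$ norms with $p>1$. Whether the endpoint $p=1$ holds for some $k=k(X)$, and whether $k=2$ is enough, was asked in \cite[\S1.3]{NY18}, where it is noted that even $X=\ell_q$ with $q>2$ was open. We answer both parts positively, and treat $k=1$ as well.

\begin{thm}\label{A}
Suppose that $X$ has modulus of uniform convexity of power type $q$. For every $k\ge1$, inequality \eqref{main} holds with $r=\max\{q,q_k\}$ and a constant depending only on $q$ and $c_X$. The same holds for functions with values in $L_1(\mu;X)$.
\end{thm}

Next we turn to the trace class $\Sone$, which has no equivalent uniformly convex norm and in which level sets are unavailable.

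\begin{thm}\label{B}
For every $T\ge16$ and every finitely supported $f:\HH_\Z^{2k+1}\to\Sone$,
\[
\bigg(\sum_{t\le T}\frac{\vv_t(f)^2}{t^2}\bigg)^{1/2}\lesssim\frac{\hh(f)}k\cdot
\begin{cases}(\log\log T)^4&\text{if }k\ge2,\\ (\log T)^{1/4+o(1)}&\text{if }k=1.\end{cases}
\]
\end{thm}

\subsubsection*{Asymptotic notation} The symbols $\lesssim,\gtrsim,\asymp,O(\cdot)$ and the letter $C$ hide constants. Outside Theorems \ref{A} and \ref{B} these may depend on $k$, and for uniformly convex targets also on $q$ and $c_X$. They never depend on the dimension of the target.

\subsection{Embeddings}
Let $\mathcal B_n$ be the ball of radius $n\ge 16$ in the word metric of $\HH_\Z^{2k+1}$, and let $c_Y(\mathcal B_n)$ be its least bi-Lipschitz distortion in $Y$.

\begin{cor}\label{cor}
For $X$ as in Theorem \ref{A} we have $c_{L_1(\mu;X)}(\mathcal B_n)\gtrsim(\log n)^{1/\max\{q,q_k\}}$. Also,
\[
\frac{\sqrt{\log n}}{(\log\log n)^4}\lesssim c_{\Sone}(\mathcal B_n)\lesssim\sqrt{\log n}\quad(k\ge2),\qquad
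(\log n)^{\frac14-o(1)}\le c_{\Sone}(\mathcal B_n)\lesssim(\log n)^{\frac14}\quad(k=1).
\]
\end{cor}

The upper bounds are known, since $\ell_1\subset\Sone$ and $c_{\ell_1}(\mathcal B_n)\lesssim(\log n)^{1/q_k}$ \cite{NY18,NY22}. One also has $c_{\ell_q}(\mathcal B_n)\lesssim(\log n)^{1/q}$; see \cite{LaN14}. So the first assertion of the corollary, and hence the exponent in Theorem \ref{A}, is optimal for $X=\ell_q$.

It was conjectured in \cite[\S1.3]{NY18} that $\HH^3_\Z$ does not embed bi-Lipschitzly into $\Sone$, and that $c_{\Sone}(\mathcal B_n)\gtrsim\sqrt{\log n}$ when $k=2$. To our knowledge it was not even known that $c_{\Sone}(\mathcal B_n)$ is unbounded. Corollary \ref{cor} proves the first conjecture. It proves the second only up to the factor $(\log\log n)^4$, which we have not been able to remove.

The same section of \cite{NY18} puts forward the guess that $\HH_\Z^3$ fails to embed into every Banach space of finite cotype. This is false.

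\begin{thm}\label{C}
The group $\HH^3_\Z$ admits a bi-Lipschitz embedding into $L_1(\mathbb T)/H^1$.
\end{thm}

By a theorem of Bourgain \cite{Bou84}, this space has cotype $2$. Thus cotype $2$ alone does not imply Theorem \ref{B}, and for $k=1$ it does not imply \eqref{main} with any finite $r$.

\subsection*{Roadmap} Section \ref{s:cont} sets up the continuous group and a martingale of averaged gradients. Section \ref{s:red} reduces Theorems \ref{A} and \ref{B} to dyadic estimates, and Section \ref{s:over} outlines their proofs. Theorem \ref{A} is proved in Section \ref{s:uc}, Theorem \ref{B} in Sections \ref{s:meas} and \ref{s:trace}, and Theorem \ref{C} in Section \ref{s:emb}. Section \ref{s:hist} discusses earlier work and open questions.

\section{The continuous setting}\label{s:cont}

\subsection{Definitions}
Let $\omega$ be the standard symplectic form on $\R^{2k}$, with standard basis $e_1,\dots,e_{2k}$. The group $\HH$ is $\R^{2k}\times\R$ with the product $(v,z)(v',z')=(v+v',z+z'+\omega(v,v')/2)$. Put $c^t=(0,t)$ and $D_tu(x)=u(xc^t)-u(x)$. Let $d$ be the Carnot--Carath\'eodory metric and $|x|=d(0,x)$, so that $|c^t|\asymp\sqrt{|t|}$. The dilations are $\mathfrak s_\rho(v,z)=(\rho v,\rho^2z)$, and in the degree of a polynomial $z$ counts twice.

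Let $\partial_v$ be the left-invariant field in direction $v\in\R^{2k}$ and $Z=\partial/\partial z$, so that $[\partial_v,\partial_{v'}]=\omega(v,v')Z$. We write $\nabla u=(\partial_{e_i}u)_i$, and $\partial_I$ for a product of $|I|$ of the fields $\partial_{e_i}$. A tuple $A=(A_i)\in X^{2k}$ is identified with the linear map $v\mapsto A_v=\sum_i v_iA_i$. In this section functions are smooth, have bounded left-invariant derivatives of all orders, and take values in finite dimensional normed spaces.

We use the scalar inequality in the following form \cite[\S3.3]{NY18}, \cite[Theorem 1.1]{NY22}: for $H\in C_c^\infty(\HH;\R)$, the $L_{q_k}(dt/t)$ norm of $t^{-1/2}\|D_tH\|_1$ is $O(\|\nabla H\|_1)$. Averaging $\|D_tH\|_1\le\|D_sH\|_1+\|D_{s+t}H\|_1$ over $s\in[t,2t]$ and using cutoffs, we get for all smooth real $H\in L_1$,
\begin{equation}\label{NY}
\big\|\big(2^j\|D_{4^{-j}}H\|_1\big)_{j\in\Z}\big\|_{\ell_{q_k}}\lesssim\|\nabla H\|_1 .
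\end{equation}

\subsection{Kernels}
For a real kernel $\kappa$ put $\kappa_j=2^{(2k+2)j}\kappa\circ\mathfrak s_{2^j}$ and $u\star\kappa(x)=\int u(xy)\kappa(y)\,dy$. Then $(u\star\kappa)\star\kappa'=u\star(\kappa'*\kappa)$, where $*$ is convolution, and $(\partial_vu)\star\kappa=-u\star\partial_v\kappa$. For $R\ge1$ define
\[
\|u\|_{(R)}=R^{-2k-2}\int\|u(x)\|e^{-|x|/R}dx,\qquad\|\kappa\|^{(R)}=\int|\kappa(y)|e^{|y|/R}dy,
\]
so that $\|u\star\kappa\|_{(R)}\le\|u\|_{(R)}\|\kappa\|^{(R)}$. Integrating $\|\cdot\|_{(R)}$ over all left translates of $u$ gives a fixed multiple of $\|u\|_1$.

Let $\phi$ be the probability density proportional to $e^{-|\cdot|}*\chi^0$, where $\chi^0\ge0$ is a smooth bump function. Put $\Phi=\phi_0*\phi_1*\phi_2*\cdots$, so that $\Phi_j=\phi_j*\Phi_{j+1}$. Then $\Phi\asymp e^{-|\cdot|}$, and each left-invariant derivative of $\Phi$ is $O(\Phi)$. Indeed, this holds for $\phi$, and $\Phi(x)$ is the mean of $\phi(x\eta^{-1})$ for a random $\eta$ such that $e^{3|\eta|/2}$ is integrable. Moreover,
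\begin{equation}\label{Ad}
\partial_v\big[\kappa(\cdot\,\eta^{-1})\big]=\big((\partial_v+\omega(\eta,v)Z)\kappa\big)(\cdot\,\eta^{-1}),
\end{equation}
where $\omega(\eta,v)$ refers to the horizontal part of $\eta$. The same bounds hold uniformly for the finite products $\phi_0*\cdots*\phi_i$.

Fix an even real $\zeta$ such that $\hat\zeta$ is supported in $\{1\le|\lambda|\le5\}$ and $\sum_j\hat\zeta(4^{-j}\lambda)=1$ for $\lambda\ne0$. Taking $\hat\zeta$ in a Gevrey class, we may assume that $\zeta$ and its derivatives are $O(e^{-|t|^{3/5}})$. Define $P_ju(x)=\int u(xc^{4^{-j}t})\zeta(t)\,dt$. Since $e^{i\lambda}\neq1$ for $\frac12\le|\lambda|\le6$, there is a convolution $S$ along the center, with a real kernel of the same decay, such that
\begin{equation}\label{S}
P_0=SD_1P_0 .
\end{equation}
Both $P_0$ and $S$ commute with $\nabla$ and $\star$, and are uniformly bounded for the norms $\|\cdot\|_{(R)}$.

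\begin{lemma}\label{kernel}
If $l\ge0$, $\|\kappa\|^{(R)}\lesssim1$ and $\|\nabla\kappa\|^{(R)}\lesssim2^l$, then $\|u\star\kappa\|_{(R)}\lesssim\sum_{i>l}2^{l-i}\|u\star\Phi_i\|_{(R)}$.
\end{lemma}
\begin{proof}
Put $u_i=u\star\Phi_i=u_{i+1}\star\phi_i$. Then $u\star\kappa=u_{l+1}\star\kappa+\sum_{i>l}u_{i+1}\star(\kappa-\kappa*\phi_i)$. Integrating along geodesics gives $\|\kappa-\kappa*\phi_i\|^{(R)}\lesssim2^l\int|y|e^{|y|}\phi_i(y)\,dy\lesssim2^{l-i}$.
\end{proof}

For a function $E$ define
\[
[E]=\sum_{i\ge1}i2^{-i}\|E\star\Phi_i\|_{(1)} .
\]
Say that a function belongs to $\mathcal E_p$ if it equals $\sum_{|J|=p-1}C_J\partial_JE$ for constant linear maps $C_J$ of norm $O(1)$. Note that $\partial_{e_i}\mathcal E_p\subset\mathcal E_{p+1}$ and $Z\mathcal E_p\subset\mathcal E_{p+2}$.

\begin{lemma}\label{neg}
Let $1\le p\le5$, and suppose that $\partial_Iu\in\mathcal E_p$ whenever $|I|=p$. Then $\|D_1^pu\|_{(1)}\lesssim[E]$. If $p=1$, then also $\|u-\int\Phi u\|_{(1)}\lesssim[E]$.
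\end{lemma}
\begin{proof}
Let $\mathcal S_p$ be the span of the functions $\partial_I\psi$ with $|I|=p$ and $\psi\in C_c^\infty$. We first recall why every $\psi\in C_c^\infty$ that annihilates the polynomials of degree less than $p$ lies in $\mathcal S_p$ (compare \cite[Chapter 1]{FS82}). In one variable, a test function is a $p$-th derivative of a test function plus a combination of derivatives of a fixed bump, whose coefficients are triangular combinations of its moments. Doing this in each variable writes $\psi$ as a sum of Euclidean derivatives of test functions, of weighted order at least $p$. Now $Z\mathcal S_a\subset\mathcal S_{a+2}$, and multiplication by a horizontal coordinate maps $\mathcal S_a$ into $\mathcal S_{a-1}$. So each horizontal Euclidean derivative maps $\mathcal S_a$ into $\mathcal S_{a+1}$, and $\psi\in\mathcal S_p$.

For such $\psi$ and $m\ge0$, integrate by parts $p$ times, use the hypothesis, and integrate back $p-1$ times. This expresses $u\star\psi_m$ as $2^{-m}$ times a finite sum of terms $(CE)\star\psi'_m$ with $\psi'\in C_c^\infty$. By Lemma \ref{kernel},
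\begin{equation}\label{psi}
\|u\star\psi_m\|_{(1)}\lesssim_\psi\sum_{i>m}2^{-i}\|E\star\Phi_i\|_{(1)} .
\end{equation}
Fix $\chi\in C_c^\infty$ with $\int\chi=1$ and vanishing moments of degrees $1,\dots,p-1$, and put $v=u\star\chi$. Summing \eqref{psi} over $m$ with $\psi=\chi_1-\chi_0$ gives $\|u-v\|_{(1)}\lesssim[E]$. Taking $m=0$ and $\psi=D_{-1}^p\chi$ gives $\|D_1^pv\|_{(1)}\lesssim[E]$. The first assertion follows.

If $p=1$, then $\|\nabla v\|_{(1)}\lesssim[E]$ by \eqref{psi}, since $\partial_{e_i}v=u\star\psi$ with $\int\psi=0$. Let $\mathcal N$ be a $1$-net of the ball $B$ of radius $\ell$ about $0$, where the constant $\ell$ is so large that $|\mathcal N|e^{1-\ell}\le\frac12$. Each $x\notin B$ satisfies $|xg|\le|x|-\ell+1$ for some $g\in\mathcal N$. Hence, if $a$ is the mean of $v$ on $B$,
\[
\|v-a\|_{(1)}\le\int_B\|v-a\|+\tfrac12\|v-a\|_{(1)}+\sum_{g\in\mathcal N}\|v(\cdot\,g)-v\|_{(1)} .
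\]
The first and third terms are $O(\sup_{|g|\le2\ell}\|v(\cdot\,g)-v\|_{(1)})=O(\|\nabla v\|_{(1)})$. So $\|u-a\|_{(1)}\lesssim[E]$, and $a$ can be replaced by $\int\Phi u$.
\end{proof}

\subsection{The gradient martingale}
Fix $f\in C_c^\infty(\HH;X)$ and an initial index $j_0$. Let $x_{j_0}$ be distributed by Haar measure, and let $x_{j+1}=x_j\xi_j$, where the $\xi_j$ are independent with densities $\phi_j$. We write $\E$ for the integral against this $\sigma$-finite measure, which is a probability once $x_{j_0}$ is fixed, and $\mathcal F_j$ for the natural filtration. Put
\[
W_j(y)=\Phi_j(x_j^{-1}y),\qquad\M_j=\int W_j\nabla f=(\nabla f\star\Phi_j)(x_j).
\]
Both are martingales, $\E W_j\equiv1$, and $\E\|\M_j\|\le\|\nabla f\|_1$. Given $\mathcal F_j$, the density of $x_{j+i}$ is comparable to $W_j$, uniformly in $i\ge1$.

\section{Initial reductions}\label{s:red}

Define $V_j(f)=2^j\|P_jf\|_1$. We will prove the following.

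\begin{prop}\label{dyadic}
Let $k\in\{1,2\}$ and $f\in C_c^\infty(\HH;X)$ with $\|\nabla f\|_1=1$.
\begin{enumerate}
\item If $X$ is finite dimensional with modulus of power type $q$, then $\|V(f)\|_{\ell_r(\Z)}\lesssim1$ for $r=\max\{q,q_k\}$.
\item Let $X$ be the Hermitian $d\times d$ matrices with the trace norm, and let $J$ be a set of $n\ge4$ integers. Then $\|V(f)\|_{\ell_2(J)}\lesssim(\log n)^4$ if $k=2$, and $\|V(f)\|_{\ell_2(J)}\lesssim n^{1/4}e^{C\sqrt{\log n}\log\log n}$ if $k=1$.
\end{enumerate}
\end{prop}

\begin{proof}[Deduction of Theorems \ref{A} and \ref{B} and Corollary \ref{cor}]
We follow \cite[\S3]{NY18}. A finitely supported $f$ takes values in a finite dimensional subspace. For $\Sone$, approximate its values by finite matrices and replace each matrix $B$ by $\big(\begin{smallmatrix}0&B\\B^*&0\end{smallmatrix}\big)$. The $L_1(\mu;X)$ case follows from the $X$ case by Minkowski's inequality. For $k>2$, sum the case $k=2$ over the cosets of $\langle a_i,b_i,a_{i'},b_{i'}\rangle$ and average over pairs $i\ne i'$. This yields the factor $1/k$.

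Let $k\le2$ and view $\HH_\Z^{2k+1}$ as a lattice in $\HH$. Extend $f$ to $F\in C_c^\infty$ by a lattice-invariant partition of unity. Extend it also to $F^\sharp$, which is constant on the left translates of a fundamental domain. Then $\|\nabla F\|_1+\|F-F^\sharp\|_1\lesssim\hh(f)$ and $\|D_tF^\sharp\|_1=\vv_t(f)$. Bernstein's inequality along the center gives $\|D_tP_jF\|_1\lesssim\min\{1,t4^j\}\|P_jF\|_1$. Hence for $t\asymp4^{-i}$,
\[
t^{-1/2}\vv_t(f)\lesssim2^{i}\hh(f)+\sum_{j}2^{-|i-j|}V_j(F).
\]
Take norms in $i\le0$ and apply Proposition \ref{dyadic}, with $n\asymp\log T$ in case (2). This proves both theorems.

For the corollary, take a noncontracting $D$-Lipschitz map on $\mathcal B_n$ that vanishes at the identity. Multiply it by an $O(1/n)$-Lipschitz cutoff that equals $1$ on $\mathcal B_{n/2}$ and is supported in $\mathcal B_{n-1}$. The product $f$ satisfies $\hh(f)\lesssim Dn^{2k+2}$, and $\vv_t(f)\gtrsim\sqrt t\,n^{2k+2}$ for $t\le n^2/C$. Now apply the theorems.
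\end{proof}

\section{Proof overview}\label{s:over}

If $\Psi$ is convex and $0\le\Psi\lesssim\|\cdot\|$, then $\E\Psi(\M_j)$ is increasing and bounded, so its increments are summable. Both proofs choose $\Psi$ so that a small increment forces $f$ to have a simple local structure.

For uniformly convex $X$ we take $\Psi$ to be the norm. A small increment means that $\nabla f$ is locally close to a scalar function times a fixed tuple. The commutation relations then show that $f$ is a fixed vector times a scalar function $x^*f$, plus a function that is close to a polynomial. The functional $x^*$ can be kept fixed until the direction of $\M_j$ has moved by a constant. We apply \eqref{NY} once on each such stopping region.

In $\Sone$ the gradient has no single direction. We split $f$ into pieces $N_\theta^{1/2}fN_\theta^{1/2}$ whose gradients point within an angle $w$ of $\theta$. Such a piece has small derivatives along $\theta^\perp$, and therefore small vertical variation. The danger is that the splitting destroys the off-diagonal part of $f$. We therefore build into $\Psi$ the entropy produced by the splitting. A recovery theorem from quantum information theory then reconstructs $\nabla f$ from the pieces, with an error controlled by the increment of $\Psi$. This proof does not use \eqref{NY}.

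\section{Uniformly convex targets}\label{s:uc}

We begin with the algebraic step.

\begin{lemma}\label{alg}
Let $A\in X^{2k}$ with $\|A\|\lesssim1$, let $e$ be a basis vector, and let $x^*$ be a unit functional with $x^*(A_e)=1$. Put $h=x^*f$, $g=f-A_eh$ and $E=\nabla f-A\,\partial_eh$. Then $\partial_Ig\in\mathcal E_5$ whenever $|I|=5$.
\end{lemma}
\begin{proof}
Write $N=\partial_e$. For each other basis vector $v$, put $\tilde v=v-x^*(A_v)e$, $T_v=\partial_{\tilde v}$ and $u_v=A_{\tilde v}h$. Since $x^*(A_{\tilde v})=0$,
\[
Ng=E_e,\qquad T_vh=x^*(E_{\tilde v}),\qquad T_vg=Nu_v+E_{\tilde v}-A_e\,x^*(E_{\tilde v}).
\]
So $Ng$, $T_{v'}u_v$ and $T_vg-Nu_v$ all lie in $\mathcal E_1$. The commutator $[N,T_v]$ is central, so $N^2T_v=2NT_vN-T_vN^2$. Applying this to $g$ gives $N^3u_v\in\mathcal E_3$.

One of the fields $T=T_{v'}$ satisfies $[T,N]=\pm Z$, and hence $TN^aZ^b=N^aZ^bT\pm aN^{a-1}Z^{b+1}$. Applying $T$ twice, we obtain first $N^2Zu_v\in\mathcal E_4$ and then $NZ^2u_v\in\mathcal E_5$. A word of length $5$ in $N$ and the $T_{v'}$ is a bounded combination of $N^5$, $N^3Z$, $NZ^2$ and words of length $5$ that end in some $T_{v'}$. So every such word maps $u_v$ into $\mathcal E_5$. Finally, a word of length $5$ applied to $g$ ends either in $N$ or in some $T_v$, and in both cases the result lies in $\mathcal E_5$.
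\end{proof}

\begin{proof}[Proof of Proposition \ref{dyadic}(1)]
Give $X^{2k}$ the $\ell_q$-sum norm, which again has modulus of power type $q$ \cite{BCL94}. Fix $j_0<j_1$. It suffices to bound $(V_j)_{j_0\le j<j_1}$.

\smallskip\noindent\emph{Step 1: stopping times.}
Let $u_j=\M_j/\|\M_j\|$, or a fixed unit vector if $\M_j=0$, and let $u_j^*$ be a measurably chosen norming functional of $u_j$. For bounded stopping times $\sigma\le\tau$,
\[
\|\M_\tau\|-u_\sigma^*(\M_\tau)\ge\|\M_\tau\|\big(2-\|u_\tau+u_\sigma\|\big).
\]
Optional stopping and uniform convexity therefore give
\begin{equation}\label{uc}
\E\big[\|\M_\tau\|\,\|u_\tau-u_\sigma\|^q\big]\lesssim\E\|\M_\tau\|-\E\|\M_\sigma\| .
\end{equation}
Let $\tau_0=j_0$. Let $\tau_{l+1}$ be the first $j>\tau_l$ with $\|u_j-u_{\tau_l}\|>\frac1{4k}$, truncated at $j_1$. Write $\mathcal T$ for the set of these times. Summing \eqref{uc} over $l$, and counting $j_0$ and $j_1$ separately, gives $\E\sum_{j\in\mathcal T}\|\M_j\|\lesssim1$.

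Put $\bar f_j=\int W_jf$ and $o_j=2^j\int W_j\|f-\bar f_j\|$. By Lemma \ref{neg} with $p=1$, translated and rescaled,
\[
o_j\lesssim\|\M_j\|+\sum_{i\ge1}i2^{-i}\,\E\big[\|\M_{j+i}\|-\|\M_j\|\,\big|\,\mathcal F_j\big].
\]
The conditional expectations are nonnegative, and $\sum_j\E(\|\M_{j+i}\|-\|\M_j\|)\lesssim i$. Hence
\begin{equation}\label{pack}
\E\sum_{j\in\mathcal T}o_j\lesssim1 .
\end{equation}

\smallskip\noindent\emph{Step 2: removing the non-scalar part.}
At time $\tau_l$ choose a basis vector $e$ and a unit functional $x^*$ with $x^*((u_{\tau_l})_e)\ge\frac1{2k}$, and put $h_l=x^*f$. For $\tau_l\le j<\tau_{l+1}$ we have $x^*((u_j)_e)\ge\frac1{4k}$, so Lemma \ref{alg} applies with $A=u_j/x^*((u_j)_e)$. Here $E=\Pi\nabla f$ for a bounded linear map $\Pi$ with $\Pi u_j=0$. Thus $\|\Pi\M_{j+i}\|\lesssim\|\M_{j+i}\|\,\|u_{j+i}-u_j\|$. Apply Lemma \ref{neg} with $p=5$ to $g=f-A_eh_l$, and use \eqref{S}. This gives
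\[
2^j\int W_j\|P_jf\|\lesssim2^j\int W_j|D_{4^{-j}}h_l|+\varepsilon_j,\qquad
\varepsilon_j=\sum_{i\ge1}i2^{-i}\,\E\big[\|\M_{j+i}\|\,\|u_{j+i}-u_j\|\,\big|\,\mathcal F_j\big].
\]
By H\"older's inequality and \eqref{uc},
\[
\E\varepsilon_j\lesssim\sum_ii2^{-i}\big(\E\|\M_{j+i}\|-\E\|\M_j\|\big)^{1/q},
\]
so $\|(\E\varepsilon_j)_j\|_{\ell_q}\lesssim1$. The integral $\E$ of $2^j\int W_j\|P_jf\|$ is $V_j$. It therefore remains to estimate the terms that involve $h_l$.

\smallskip\noindent\emph{Step 3: the scalar part.}
Fix $l$ and write $\sigma=\tau_l$, $\tau=\tau_{l+1}$, $h=h_l$ and $\E'=\E[\,\cdot\,|\mathcal F_\sigma]$. We work on the event $\sigma<j_1$. Define
\[
b_i=W_i\cdot(h-x^*\bar f_i),\qquad H=b_\sigma-\E'b_\tau .
\]
Since $\E'W_\tau=W_\sigma$, the terms containing $\nabla h$ cancel in $\nabla H$. As $|\nabla W_i|\lesssim2^iW_i$, we get $\|\nabla H\|_1\lesssim o_\sigma+\E'o_\tau$.

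Let $j\ge\sigma$ and $D=D_{4^{-j}}$. If $i\le j$, then $|DW_i|\lesssim4^{i-j}W_i$, and therefore $2^j\|Db_i-W_iDh\|_1\lesssim2^{i-j}o_i$. If $i>j$, then $2^j\|Db_i\|_1\lesssim2^{j-i}o_i$. Moreover, $W_\sigma-\E'[\mathbf 1_{\tau\le j}W_\tau]=\E'[\mathbf 1_{\tau>j}W_j]$, which is a nonnegative function. Applying $D$ to the definition of $H$ now yields
\[
\E'\Big[\mathbf 1_{\tau>j}\,2^j\int W_j|Dh|\Big]\lesssim2^j\|DH\|_1+2^{\sigma-j}o_\sigma+\E'\big[2^{-|\tau-j|}o_\tau\big].
\]
By \eqref{NY}, the $\ell_{q_k}$ norm over $j\ge\sigma$ of the right side is $O(o_\sigma+\E'o_\tau)$. Integrate, sum over $l$, and use Minkowski's inequality and \eqref{pack}.
\end{proof}

\section{Measuring the direction of a matrix-valued gradient}\label{s:meas}

In this section all matrices are Hermitian unless stated otherwise. We write $\|\cdot\|$ for the trace norm, and $\|A\|=\sum_i\|A_i\|$ for a $2k$-tuple of $d\times d$ matrices. For a family $\bN=(N_\theta)$ of positive semidefinite matrices, put
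\[
N=\sum_\theta N_\theta,\qquad\PP_\theta B=N_\theta^{1/2}BN_\theta^{1/2}.
\]
If $N\le2$, then $\sum_\theta\|\PP_\theta B\|\le2\|B\|$.

\begin{prop}\label{key}
There is $w_0>0$ such that for every $0<w\le w_0$ and every $d$ there are a finite set $\Theta$ of unit vectors in $\R^{2k}$ and a convex function $\Psi$, with $0\le\Psi(A)\le2\|A\|$, that have the following property. For each tuple $\bar A$ there are a linear functional $\ell\le\Psi$ with $\ell(\bar A)=\Psi(\bar A)$ and a family $(N_\theta)_{\theta\in\Theta}$ with $N\le2$ such that every compactly supported signed measure $\lambda$ on tuples satisfies
\begin{align}
\|\bA\|&\lesssim\sum_\theta\|\PP_\theta\bA_\theta\|+\frac{\sqrt{\log(1/w)}}w\,e,\label{ka}\\
\sum_\theta\max_{\tau\perp\theta,\,|\tau|=1}\|\PP_\theta\bA_\tau\|&\lesssim w\|\bA\|+e+\frac{e'}w .\label{kb}
\end{align}
Here $\bA=\int A\,d\lambda$, $\Delta=\Psi-\ell$, $e=\int\sqrt{\|A\|\Delta(A)}\,d|\lambda|$ and $e'=\int\Delta\,d|\lambda|$.
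\end{prop}

\subsection{Two convex functionals}
We use standard properties of fidelity and entropy, which can be found in \cite{Wat18}. For $X,Y\ge0$ let
\[
\beta(X,Y)=\tr X+\tr Y-2\|X^{1/2}Y^{1/2}\|
\]
be the squared Bures distance. It is jointly convex. It equals the minimum of $\|a-b\|_2^2$ over square matrices with $aa^*=X$ and $bb^*=Y$, and therefore
\begin{equation}\label{bures}
\|X-Y\|\le2\sqrt{\beta(X,Y)\tr Y}+\beta(X,Y).
\end{equation}
We have $\beta(\PP_\theta X,\PP_\theta Y)=\tr N_\theta(X+Y)-2\|X^{1/2}N_\theta Y^{1/2}\|$. This is concave in $N_\theta$. By the triangle and Cauchy--Schwarz inequalities, it decreases by at most $2\tr N'(X+Y)$ when $N_\theta$ is replaced by $N_\theta-N'$ with $0\le N'\le N_\theta$. Finally, for every $K>0$,
\begin{equation}\label{tangent}
\beta(X,Y)=\tr(1-K)X+\tr(1-K^{-1})Y+\beta\big(K^{1/2}XK^{1/2},K^{-1/2}YK^{-1/2}\big).
\end{equation}

Let $\mathsf S(X)=-\tr X\log X$ and $\mathsf D(X\|Y)=\tr X(\log X-\log Y)$. Suppose that $|\Theta|=m\ge2$, and put $\epsilon=m^{-4}$ and $\hat N_\theta=N_\theta+\epsilon N$. For a matrix $B$, let $\rho$ be the block matrix $(\hat N_\theta^{1/2}B\hat N_{\theta'}^{1/2})_{\theta,\theta'}$. Let $\rho^\flat$ be its block diagonal part, and let $\rho^\sharp=\frac12(\rho+\rho^\flat)$. If $B\ge0$, then $\frac12\rho^\flat\le\rho^\sharp\le m\rho^\flat$, and we define
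\[
\mathcal J(B,\bN)=\mathsf S(\rho^\flat)-\mathsf S(\rho^\sharp)=\mathsf D(\rho^\sharp\|\rho^\flat).
\]

\begin{lemma}\label{J}
The function $\mathcal J$ is convex in $B$, concave in $\bN$, and positively homogeneous in each. It satisfies $0\le\mathcal J\le2\log m\tr NB$. Moreover:
\begin{enumerate}
\item If $0\le N'\le N_\theta$, then the derivative of $\mathcal J$ along $N_\theta-tN'$ at $t=0^+$ is at least $-C\log m\tr N'B$.
\item At $\bar B>0$ the differential in $B$ satisfies $|d\mathcal J[B]|\le2\log m\tr NB$ for all $B\ge0$.
\item There is a linear trace-norm contraction $\mathcal R$, depending only on $\bar B$ and $\bN$, such that
\[
\|\rho^\sharp-\mathcal R\rho^\flat\|^2\le8\tr(NB)\,\big(\mathcal J(B,\bN)-d\mathcal J[B]\big)\qquad\text{for all }B\ge0.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Convexity in $B$ is the joint convexity of $\mathsf D$. The bounds on $\mathcal J$ follow from the operator monotonicity of the logarithm.

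Choose unit vectors $c_\theta\in\R^m$ whose pairwise inner products are $\frac12$, and put $\tau_\theta=B^{1/2}\hat N_\theta B^{1/2}$. Then $\rho^\flat$ has the same nonzero spectrum as $\tau=\bigoplus\tau_\theta$, and $\rho^\sharp$ has the same nonzero spectrum as $\mathcal N\tau=\sum c_\theta c_\theta^*\otimes\tau_\theta$. So $\mathcal J=\mathsf S(\tau)-\mathsf S(\mathcal N\tau)$. The map $\mathcal N$ is completely positive and trace preserving. By the monotonicity of $\mathsf D$ under such maps, $\mathcal J$ is concave in $\tau$, and hence in $\bN$.

For (1), work on the support of $T=B^{1/2}NB^{1/2}$. There $\tau_\theta\ge\epsilon T$, while $\mathcal N\tau$ is invertible and at most $2m\,I\otimes T$. The derivative in a direction $\dot\tau\ge0$ is
\[
\tr\mathcal N(\dot\tau)\log\mathcal N\tau-\tr\dot\tau\log\tau\le\log(2m/\epsilon)\tr\dot\tau .
\]
For the direction induced by $N'$ we have $\tr\dot\tau\le2\tr N'B$, which proves (1).

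For the rest, work on the range of $N$ in each block, where $\bar\rho^\sharp$ and $\bar\rho^\flat$ are invertible. Then $d\mathcal J[B]=\tr\rho^\sharp(\log\bar\rho^\sharp-\log\bar\rho^\flat)$. This gives (2), as well as
\[
\mathcal J(B,\bN)-d\mathcal J[B]=\mathsf D(\rho^\sharp\|\bar\rho^\sharp)-\mathsf D(\rho^\flat\|\bar\rho^\flat).
\]
We now use the theorem of Junge, Renner, Sutter, Wilde and Winter \cite[Theorem 2.1 and Remark 2.2]{JRSWW}. For $Y>0$ and a completely positive trace-preserving map $\mathcal M$ with $\mathcal MY>0$, it provides another such map $\mathcal R$ for which every $X\ge0$ of trace one satisfies
\[
\mathsf D(X\|Y)-\mathsf D(\mathcal MX\|\mathcal MY)\ge-2\log\big\|X^{1/2}(\mathcal R\mathcal MX)^{1/2}\big\|.
\]
By the Fuchs--van de Graaf inequality, the right side is at least $\frac14\|X-\mathcal R\mathcal MX\|^2$. Take $\mathcal M$ to be the passage to the block diagonal, $Y=\bar\rho^\sharp$ and $X=\rho^\sharp/\tr\rho^\sharp$. This proves (3).
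\end{proof}

\subsection{Proof of Proposition \ref{key}}
\emph{Step 1: the potential.}
Put $\mu=w^2$ and $\kappa=\mu/\log(1/w)$. Choose $\Theta$, with $1/w\le m\le w^{-C}$, whose convex hull contains the ball of radius $1-\mu/8$. For $\theta\in\Theta$, fix an orthonormal basis $(\tau_i)$ of $\theta^\perp$ and put
\[
U_\theta=\{(1-\mu)\theta\pm w\tau_i\}_i,\qquad U=\{\pm e_i/2\}_i .
\]
The points of $U_\theta$ have length at most $1-\mu/3$, and their mean is $(1-\mu)\theta$.

For a tuple $A$ and a matrix $\sigma$, write $B_\nu=\sigma-A_\nu$. Let $\mathcal D$ be the convex cone of pairs $(A,\sigma)$ such that $B_\nu\ge0$ for all $|\nu|\le1-\mu/4$. Since $B_\nu$ is affine in $\nu$ and $B_0=\sigma$, on $\mathcal D$ we have
\begin{equation}\label{dom}
B_\nu\ge\tfrac\mu{12}\sigma\quad(\nu\in U_\theta),\qquad\tfrac13\sigma\le B_\nu\le2\sigma\quad(\nu\in U).
\end{equation}
With a small constant $\gamma>0$, define on $\mathcal D$
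\[
\mathcal L(A,\sigma,\bN)=\tr\sigma-\sum_\theta\tr N_\theta B_\theta+\gamma\sum_\theta\sum_{\nu\in U_\theta}\beta(\PP_\theta B_\nu,\mu\PP_\theta\sigma)+\kappa\sum_{\nu\in U}\mathcal J(B_\nu,\bN).
\]
This is continuous, convex in $(A,\sigma)$ and concave in $\bN$. Also $\mathcal L-\tr\sigma$ is positively homogeneous in $\bN$. Call $\sigma$ \emph{feasible} for $A$ if $(A,\sigma)\in\mathcal D$ and $\mathcal L(A,\sigma,\bN)\le\tr\sigma$ for every $\bN$. Let $\Psi(A)$ be the least trace of a feasible $\sigma$. Feasible pairs form a closed convex cone, so $\Psi$ is convex and positively homogeneous.

The matrix $\sigma_0=2\sum_i|A_i|$ satisfies $\frac12\sigma_0\le B_\nu\le\frac32\sigma_0$ for $|\nu|\le1$. Hence, when $\gamma$ and $w_0$ are small,
\begin{equation}\label{slater}
\mathcal L(A,\sigma_0,\bN)\le\tr\sigma_0-\tfrac14\tr N\sigma_0 .
\end{equation}
In particular $\Psi(A)\le2\|A\|$.

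\smallskip\noindent\emph{Step 2: a saddle point.}
The functionals $\ell$ and the families $\bN$ in the statement range over compact sets, and the conclusion passes to limits. So we may assume that $\bar A_1$ is invertible. For the same reason we may assume that $\lambda$ is finitely supported.

Let $\bar\sigma$ be a minimizer for $\bar A$. Since $\bar\sigma\ge\pm\bar A_1/2$, we have $\bar\sigma>0$. The last two sums in $\mathcal L$ are nonnegative, so feasibility forces $\bar B_\theta\ge0$ for all $\theta\in\Theta$. By the choice of $\Theta$, the pair $(\bar A,\bar\sigma)$ is then interior to $\mathcal D$.

Apply Sion's minimax theorem on the compact convex set $\{\sigma:(\bar A,\sigma)\in\mathcal D,\ \tr\sigma\le2\tr\sigma_0\}$. Since $\sup_\bN\mathcal L$ equals $\tr\sigma$ for feasible $\sigma$ and $+\infty$ otherwise, we get $\sup_\bN\min_\sigma\mathcal L=\Psi(\bar A)$. The supremum is attained, by \eqref{slater}. Fix a maximizer $\bN$. Then $\mathcal L(\bar A,\bar\sigma,\bN)=\Psi(\bar A)$, the family $\bN$ maximizes $\mathcal L(\bar A,\bar\sigma,\cdot)$, and $\bar\sigma$ is an interior minimizer of $\mathcal L(\bar A,\cdot,\bN)$.

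\smallskip\noindent\emph{Step 3: the optimality conditions.}
Decrease $N_\theta$ in a direction $N'$ with $0\le N'\le N_\theta$. Maximality, the bound for $\beta$ above, and Lemma \ref{J}(1) give
\[
\tr N'\bar B_\theta\le2\gamma\sum_{\nu\in U_\theta}\tr N'(\bar B_\nu+\mu\bar\sigma)+C\mu\tr N'\bar\sigma .
\]
We have $\sum_{\nu\in U_\theta}\bar B_\nu=|U_\theta|\big((1-\mu)\bar B_\theta+\mu\bar\sigma\big)$. So if $\gamma\le1/(4|U_\theta|)$, then $\tr N'\bar B_\theta\lesssim\mu\tr N'\bar\sigma$. Since $N'=\PP_\theta Q$ is allowed for every $0\le Q\le1$, this means that $\PP_\theta\bar B_\theta\le C\mu\PP_\theta\bar\sigma$. Combining this with the same identity and with \eqref{dom}, we obtain
\[
\tfrac1{12}\mu\PP_\theta\bar\sigma\le\PP_\theta\bar B_\nu\le C\mu\PP_\theta\bar\sigma\qquad(\nu\in U_\theta),
\]
where $C$ does not depend on $\gamma$.

On the range of $N_\theta$, let $K=K_{\theta,\nu}>0$ solve $K\bar XK=\bar Y$, where $\bar X=\PP_\theta\bar B_\nu$ and $\bar Y=\mu\PP_\theta\bar\sigma$. Thus $K=\bar X^{-1/2}(\bar X^{1/2}\bar Y\bar X^{1/2})^{1/2}\bar X^{-1/2}$. Operator monotonicity of the square root shows that $K$ and $K^{-1}$ have operator norm $O(1)$. For this $K$, the last term of \eqref{tangent} is nonnegative and vanishes at $(\bar X,\bar Y)$. So the linear terms of \eqref{tangent} form the differential of $\beta$ at that point.

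The function $\mathcal L(\cdot,\cdot,\bN)$ is differentiable at $(\bar A,\bar\sigma)$, and its derivative in $\sigma$ vanishes there. By Lemma \ref{J}(2), every $\dot\sigma\ge0$ therefore satisfies
\[
|\tr\dot\sigma-\tr N\dot\sigma|\lesssim(\gamma+\mu)\tr N\dot\sigma .
\]
We now fix $\gamma$, and then $w_0$, small enough to conclude that $\frac12\le N\le2$.

\smallskip\noindent\emph{Step 4: approximate linear relations.}
Let $\ell$ be the tangent of $\mathcal L(\cdot,\cdot,\bN)$ at $(\bar A,\bar\sigma)$. It is linear and does not depend on $\sigma$. For any $A$, with minimizer $\sigma=\sigma(A)$, we have $\Psi(A)=\tr\sigma\ge\mathcal L(A,\sigma,\bN)$. Subtracting the tangent gives
\begin{equation}\label{breg}
\Delta(A)\ge\gamma\sum_\theta\sum_{\nu\in U_\theta}\beta_{\theta,\nu}+\kappa\sum_{\nu\in U}\big(\mathcal J(B_\nu,\bN)-d\mathcal J[B_\nu]\big)\ge0 .
\end{equation}
Here $d\mathcal J$ is taken at $\bar B_\nu$, and $\beta_{\theta,\nu}$ is the last term of \eqref{tangent} for $X=\PP_\theta B_\nu$ and $Y=\mu\PP_\theta\sigma$. In particular $\ell\le\Psi$. Hence $\Delta(A)\le4\|A\|$ and $e'\le2e$.

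By \eqref{bures}, \eqref{breg} and Cauchy--Schwarz,
\[
\sum_\theta\sum_{\nu\in U_\theta}\big\|\PP_\theta B_\nu-\mu K_{\theta,\nu}^{-1}(\PP_\theta\sigma)K_{\theta,\nu}^{-1}\big\|\lesssim w\sqrt{\|A\|\Delta(A)}+\Delta(A).
\]
Put $\mathbf s=\int\sigma(A)\,d\lambda$ and $\bB_\nu=\mathbf s-\bA_\nu$. Integrate the last relation against $\lambda$. Then take differences and the mean over $\nu\in U_\theta$. This gives
\[
w\sum_{\theta,i}\|\PP_\theta\bA_{\tau_i}\|+\sum_\theta\big\|\PP_\theta\big(\mathbf s-(1-\mu)\bA_\theta\big)\big\|\lesssim\mu\sum_\theta\|\PP_\theta\mathbf s\|+we+e' .
\]
Write $G=\sum_\theta\|\PP_\theta\bA_\theta\|$, so that $G\lesssim\|\bA\|$. Since $\mu$ is small, the last display implies
\begin{equation}\label{pieces}
\sum_\theta\|\PP_\theta\mathbf s\|\lesssim G+we+e',\qquad\sum_{\theta,i}\|\PP_\theta\bA_{\tau_i}\|\lesssim wG+e+e'/w .
\end{equation}
This proves \eqref{kb}.

Finally fix $\nu\in U$, and let $\rho,\rho^\flat,\rho^\sharp$ be the block matrices of $\bB_\nu$. Integrating Lemma \ref{J}(3) against $\lambda$ and using \eqref{breg} gives $\|\rho^\sharp\|\le\|\rho^\flat\|+C\kappa^{-1/2}e$. We have $\rho=2\rho^\sharp-\rho^\flat$, and $\|\rho\|\ge\frac12\|\bB_\nu\|$ because $N\ge\frac12$. Also $\hat N_\theta^{1/2}-N_\theta^{1/2}$ has operator norm at most $\sqrt{2\epsilon}$. Therefore
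\[
\|\bB_\nu\|\lesssim\sum_\theta\|\PP_\theta\bB_\nu\|+m\sqrt\epsilon\,\|\bB_\nu\|+\kappa^{-1/2}e .
\]
The middle term can be absorbed, as $m\sqrt\epsilon\le w$. By \eqref{pieces}, the first term is $O(G+e/w)$. Since $\bA_i=\bB_{-e_i/2}-\bB_{e_i/2}$, this proves \eqref{ka}.\qed

\section{The inequality for the trace class}\label{s:trace}

We now prove Proposition \ref{dyadic}(2). Put $L=2\lceil\log_2n\rceil$. For $m\ge0$ define
\[
b_m(j)=\|P_j\nabla f\star\Phi_{j+m}\|_1\lesssim1,\qquad a_m=2^{-m}\|b_m\|_{\ell_2(J)},\qquad\Sigma_m=\sum_{i\ge m}a_i\lesssim2^{-m}\sqrt n .
\]
Apply \eqref{S} and Lemma \ref{neg} with $p=1$ to $P_jf$, and integrate over translates. This gives $V_j\lesssim\sum_ii2^{-i}b_i(j)$, and hence
\begin{equation}\label{VS}
\|V\|_{\ell_2(J)}\lesssim L\Sigma_0+1 .
\end{equation}

Given $w\le w_0$ with $\log(1/w)\lesssim L$, take $\Psi$ from Proposition \ref{key} and put $\Delta_j=\E\Psi(\M_{j+L})-\E\Psi(\M_{j-L})$. The sequence $\E\Psi(\M_j)$ is nondecreasing and bounded, so $\sum_j\Delta_j\lesssim L$.

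\begin{lemma}\label{rec}
Let $0\le m\le l\le L/2$. With the index $j$ suppressed,
\begin{align}
2^{-m}b_m&\lesssim w2^m\sum_{i>m}2^{-i}b_i+\sqrt\Delta+2^{m-L}+\frac{\sqrt{L\Delta}}{w2^m}&&\text{if }k=2,\label{r2}\\
2^{-m}b_m&\lesssim(w4^l+1)\sum_{i>l}2^{-i}b_i+2^l\sqrt\Delta+2^{2l-L}+\frac{\sqrt{L\Delta}}{w2^m}&&\text{if }k=1.\label{r1}
\end{align}
\end{lemma}
\begin{proof}
If $\Delta_j>w^2$, both bounds follow from $b_m\lesssim1$. So assume that $\Delta_j/w\le\sqrt{\Delta_j}$. Rescale so that $j=0$, condition on $x_{-L}$, and translate so that $x_{-L}=0$. Put $R=2^L$. Apply Proposition \ref{key} to $\bar A=\M_{-L}$, and put $u_\theta=\PP_\theta P_0f$. Write
\[
\delta'=\E[\Psi(\M_L)\,|\,x_{-L}]-\Psi(\M_{-L}),\qquad\delta=\big(\delta'\,\E[\|\M_L\|\,|\,x_{-L}]\big)^{1/2}.
\]
Their integrals over $x_{-L}$ are $\Delta_0$ and $O(\sqrt{\Delta_0})$ respectively. Since $\ell$ is linear, $\delta'$ is the conditional mean of $(\Psi-\ell)(\M_L)$.

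Let $A=\nabla f\star\Phi_L$. For $0\le i<L$ we have $P_0\nabla f\star\Phi_i=A\star\kappa$, where $\kappa=P_0(\phi_i*\cdots*\phi_{L-1})$ satisfies $\|\kappa\|^{(R)}\lesssim1$. For each $x$, apply \eqref{ka} and \eqref{kb} to the image of $\kappa(y)\,dy$ under $y\mapsto A(xy)$. Then integrate against the weight of $\|\cdot\|_{(R)}$, which is comparable to the conditional density of $x_L$. Writing $\tilde b_i=\|P_0\nabla f\star\Phi_i\|_{(R)}$, we obtain
\begin{equation}\label{loc}
\tilde b_i\lesssim\sum_\theta\|\partial_\theta u_\theta\star\Phi_i\|_{(R)}+\frac{\sqrt L}w\,\delta,\qquad
\sum_\theta\|\partial_{\tau(\theta)}u_\theta\star\Phi_i\|_{(R)}\lesssim w\tilde b_i+\delta+\frac{\delta'}w
\end{equation}
for any unit vectors $\tau(\theta)\perp\theta$. In addition, for all $i\ge0$ and any unit vectors $\nu(\theta)$,
\begin{equation}\label{triv}
\sum_\theta\|\partial_{\nu(\theta)}u_\theta\star\Phi_i\|_{(R)}\lesssim\tilde b_i .
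\end{equation}

Fix $\theta$ and write $u=u_\theta$. Take $a,b\in\R^{2k}$ with $\omega(a,b)=1$, $|a|\le2^l$ and $|b|\le1$. Let $\gamma:[0,4]\to\HH$ be the horizontal path from $0$ to $c$ with successive velocities $a,b,-a,-b$. By \eqref{S} we have $u=SD_1u$, and $D_1u(x)=\int_0^4(\partial_{\gamma'(s)}u)(x\gamma(s))\,ds$. Hence
\[
\partial_\theta u\star\Phi_m=-\int_0^4(\partial_{\gamma'(s)}u)\star\kappa^s\,ds,\qquad\kappa^s(y)=\big(S^*\partial_\theta(\Phi_m)\big)(y\gamma(s)^{-1}).
\]
Since $|\gamma(s)|\lesssim2^l\le R$, we have $\|\kappa^s\|^{(R)}\lesssim2^m$. In \eqref{Ad} we can let $Z$ fall on the kernel of $S$, so $\|\nabla\kappa^s\|^{(R)}\lesssim2^{m+l}$. By Lemma \ref{kernel},
\begin{equation}\label{loop}
\|\partial_\theta u\star\Phi_m\|_{(R)}\lesssim2^m\sum_{i>l}2^{l-i}\big(\|\partial_au\star\Phi_i\|_{(R)}+\|\partial_bu\star\Phi_i\|_{(R)}\big).
\end{equation}

If $k=2$, take $l=m$ and choose $a,b$ to be unit vectors in $\theta^\perp$. This is possible because $\theta^\perp$ contains a complex line. If $k=1$, take $a\perp\theta$ of length $2^l$ and $b=2^{-l}\theta$. Insert \eqref{loop} into the first estimate of \eqref{loc} with $i=m$. Bound the derivatives along $\theta^\perp$ with $i<L$ by the second estimate of \eqref{loc}, and all other terms by \eqref{triv}. The resulting inequality no longer involves $\bN$ or $\ell$. Integrating it over $x_{-L}$ gives \eqref{r2} and \eqref{r1}.
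\end{proof}

Suppose that $k=2$. For $m<L/2$ take $w=\eta2^{-m}/L$, where $\eta$ is a small constant. Taking $\ell_2(J)$ norms in \eqref{r2} gives
\[
a_m\le\frac{C\eta}L\Sigma_0+\frac C\eta L^2 .
\]
Sum over $m<L/2$ and use $\Sigma_{L/2}\lesssim1$. For small $\eta$ the term with $\Sigma_0$ is absorbed, and $\Sigma_0\lesssim L^3$. By \eqref{VS}, $\|V\|_{\ell_2(J)}\lesssim L^4$.

Suppose that $k=1$. For $m\le l\le L/4$ take $w=w_04^{-l}$. Then \eqref{r1} gives $a_m\lesssim\Sigma_l+L2^{2l-m}$. Consequently,
\[
\Sigma_m\le Cs\big(\Sigma_{m+s}+L2^{m+2s}\big)\qquad\text{whenever }s\ge1\text{ and }m+s\le L/4 .
\]
Take $s=\lceil\sqrt L\rceil$ and iterate $p=\lfloor L/(8s)\rfloor$ times. Since $2^{L/8}\asymp n^{1/4}$,
\[
\Sigma_0\lesssim(Cs)^p\big(2^{-ps}\sqrt n+L2^{(p+1)s}\big)\lesssim n^{1/4}e^{C\sqrt L\log L}.
\]
Together with \eqref{VS}, this completes the proof.\qed

\section{An embedding into a space of cotype 2}\label{s:emb}

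We prove Theorem \ref{C}. Let $H^1_-\subset L_1(\mathbb T)$ consist of the functions whose Fourier coefficients at positive integers vanish. The quotient $Y=L_1/H^1_-$ is isometric to $L_1/H^1$. By Ostrovskii's theorem \cite{Ost12}, a locally finite metric space embeds bi-Lipschitzly into a Banach space if its finite subsets do so with bounded distortion. The word metric is comparable to $d$, so it suffices to embed each finite $K\subset\HH$, with $k=1$, into $Y$ with distortion $O(1)$. By scaling we may assume that $K$ has diameter at most $1$.

Write $\partial_1,\partial_2$ for the two horizontal fields, and define
\[
\psi(v,z)=\big(1+\tfrac14|v|^2+iz\big)^{-4}.
\]
Direct computation gives $(\partial_1+i\partial_2)\psi=0$ and $|\nabla\psi|+|\nabla^2\psi|\lesssim|\psi|\asymp(1+|\cdot|)^{-8}$.

Fix a large integer $n$. For $0\le j\le n$ let $\mathcal N_j$ be a maximal $2^{-j}$-separated subset of $K$. For $y\in\mathcal N_j$ put $\psi_{j,y}(x)=2^{-j}\psi(\mathfrak s_{2^j}(y^{-1}x))$. List the pairs $(j,y)$ in order of nondecreasing $j$, and assign to them the frequencies $n_{j,y}=1,3,9,\dots$. With a small constant $\eta>0$, define functions of $(x,\xi)\in\HH\times\mathbb T$ by $p_{-1}=1$ and
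\[
g_j(x,\xi)=\eta\sum_{y\in\mathcal N_j}p_{j-1}(y,\xi)\,\xi^{n_{j,y}}\psi_{j,y}(x),\qquad p_j=p_{j-1}+2\operatorname{Re}\partial_1g_j .
\]
As in a Riesz product, uniqueness of balanced ternary expansions gives three facts. Each $g_j(x,\cdot)$ has only positive frequencies. Each $p_j(x,\cdot)$ has mean $1$. The coefficient of $g=\sum_{j\le n}g_j$ at frequency $n_{j,y}$ is $\eta\psi_{j,y}(x)$.

We claim that for every fixed $\xi$ and every $j\ge 0$,
\begin{equation}\label{pos}
\tfrac56p_{j-1}\le p_j\le\tfrac76p_{j-1},\qquad|\nabla p_j|\le2^jp_j .
\end{equation}
In particular $p_j>0$. Suppose that \eqref{pos} holds for all indices below $j$. Given $x$ and $y$, let $i\le j-1$ be the largest index with $2^id(x,y)\le1$, or $i=-1$ if no nonnegative index has this property. Then $p_i(y)\le e\,p_i(x)$, and so
\[
p_{j-1}(y)\le e\,2^{j-1-i}p_{j-1}(x)\lesssim\big(1+2^jd(x,y)\big)p_{j-1}(x).
\]
Since $\sum_{y\in\mathcal N_j}(1+2^jd(x,y))^{-7}\lesssim1$, it follows that $|\partial_1g_j|+2^{-j}|\nabla\partial_1g_j|\le C\eta\,p_{j-1}$. If $C\eta\le\frac1{12}$, this gives \eqref{pos} for $j$.

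Let $F(x)\in Y$ be the class of $g(x,\cdot)$. We have $p_n=1+\partial_1g+\overline{\partial_1g}$, so $\partial_1F$ is the class of the probability density $p_n$. Thus $\|\partial_1F\|\le1$. Since $\partial_2F=i\partial_1F$, the map $F$ is $1$-Lipschitz.

Conversely, let $x\neq x'$ be points of $K$, and let $\Lambda$ be a large constant. If $n$ is large enough, there is $j\le n$ with $\Lambda\le2^jd(x,x')<2\Lambda$. Choose $y\in\mathcal N_j$ within distance $2^{-j}$ of $x$. The Fourier coefficient at $n_{j,y}$ is a functional of norm at most $1$ on $Y$. Hence
\[
\|F(x)-F(x')\|\ge\eta\,|\psi_{j,y}(x)-\psi_{j,y}(x')|\ge\eta2^{-j}\big(C^{-1}-C\Lambda^{-8}\big)\gtrsim d(x,x').\qed
\]

\section{Historical comments and directions for further research}\label{s:hist}

Cheeger and Kleiner \cite{CK10} showed that the Heisenberg group does not embed into $L_1$. A rate was obtained in \cite{CKN11}, and the sharp rates in \cite{NY18,NY22}. The qualitative statement was extended to nonabelian nilpotent Lie groups in \cite{EGLNN}. Vertical versus horizontal inequalities with $p>1$ originate in \cite{ANT13,LaN14}, and were extended to nilpotent groups by Ryoo \cite{Ryo}. The continuous Heisenberg group was known not to embed into $\Sone$, because $\Sone$ has the Radon--Nikod\'ym property. As explained in \cite[\S2.1]{NY18}, that argument says nothing about finite balls.

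Several of our tools have close antecedents. Telescoping the norm along a martingale in a uniformly convex space goes back to Pisier \cite{Pis75}. The principle that differential constraints restrict the martingale of a gradient in $L_1$ is developed in \cite{ASW21}. The stopping times of Section \ref{s:uc} play the part that corona decompositions play in \cite{NY18}. Without its last two sums, the minimax problem of Section \ref{s:meas} is the classical problem of finding an optimal quantum measurement \cite{YKL75}. The recovery theorem \cite{JRSWW} is a quantitative form of Petz's theory of sufficiency. The contrast between Theorems \ref{B} and \ref{C} parallels a linear one: $\Sone$ is uniformly convex in the complex sense, while $L_1/H^1$ has no equivalent norm of that kind \cite{HP89}.

\subsection{The last logarithms} It remains open whether \eqref{main} holds for $\Sone$ with $r=q_k$. Our argument treats each horizontal frequency separately and pays for the entropy of a measurement at each one, so it cannot reach this bound in its present form.

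\subsection{Which spaces contain a Heisenberg group?} Theorem \ref{C} rules out finite cotype as the criterion, but it does not supply another one. Its proof suggests that complex convexity is relevant. That proof also uses $k=1$, through the relation $\partial_2F=i\partial_1F$. We do not know whether $\HH_\Z^5$ embeds into $L_1/H^1$.

\end{document}
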